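# Asymptotic completeness of a massive Fermi field at weak coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a massive Fermi field in $\mathbb R^d$ with a small translation invariant polynomial interaction. There is an ultraviolet cutoff but no space cutoff. The interaction may polarize the vacuum and change the number of particles. We prove that scattering states span the whole vacuum Hilbert space, under a bound on the coupling constant that does not depend on the energy. The proof has two parts: a convergent perturbation theory of the Liouvillean, and a propagation estimate based on local conservation laws and the Pauli principle.

## 1. Introduction

We study a Fermi field of mass $m>0$ in $\mathbb R^d$ with $\nu$ internal components. Its formal Hamiltonian is
$$H^{\rm bare}=d\Gamma(\omega)+\kappa V,\qquad \omega(k)=\sqrt{m^2+|k|^2}.\tag{1.1}$$
Here $V$ is a translation invariant even Wick polynomial involving only momenta $|k|\le\Lambda$. The cutoff $\Lambda$ is arbitrary but fixed. The main example is the Dirac field in $d=3$ with $V=\int{:}(\bar\psi_\Lambda\psi_\Lambda)^2{:}\,dx$.

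Such an interaction acts throughout space and creates particles from the vacuum. One expects nevertheless that every state of the vacuum sector eventually falls apart into freely moving quasiparticles. This property is called *asymptotic completeness*. Proving it for a translation invariant field with particle production is an old open problem, and so far only the lowest part of the energy spectrum has been accessible.

Our main result solves this problem for (1.1). The precise assumptions, which include a symmetry preventing mass splitting, are listed in Subsection 2.1.

**Theorem 1.1.** *Let $d\ge3$, or let $\nu=1$ and $d\ge1$. There is $\kappa_0>0$ such that the following holds for $|\kappa|\le\kappa_0$.*

1. *The dynamics has a pure translation invariant ground state. Its representation contains a stable quasiparticle with dispersion relation $e=\omega+O(\kappa)$.*
2. *The incoming scattering states span the whole representation space, and so do the outgoing ones. In particular, energy and momentum are jointly unitarily equivalent to $d\Gamma(e)$ and $d\Gamma(k)$.*

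The constant $\kappa_0$ is independent of the energy. A state of energy $E$ can contain about $E/m$ particles, so the total strength of their interaction need not be small.

The second result shows that the scattering is in general nontrivial and inelastic.

**Theorem 1.2.** *The scattering operator is unitary. To first order in $\kappa$ it is given by the Fermi Golden Rule amplitude of the terms of $V$ with at least two creation and two annihilation operators.*

The proof consists of two steps:

1. the construction of quasiparticles;
2. the analysis of their propagation.

The first step resembles the way Dereziński and Pettinari [DP] organize perturbation theory for the Bose gas. They work with the Liouvillean and cancel the extensive contribution of the reference state, so that only commutators remain. They then sort the vertices by the numbers of quasiparticles created and destroyed. A vertex damps a quasiparticle only if the delta function in its Golden Rule can be satisfied, as happens for the decay of a phonon.

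For the dispersion relation (1.1), neither the vacuum vertices nor the decay vertices can satisfy it. We use this to remove them to all orders. As a formal series, such a dressing goes back to [GS, F]. Our convergence proof uses norms and iterations of the kind found in [ADHH, BHM, FP].

The second step follows the scheme of $N$-body scattering theory [SS, G, D] and its Fock space version [DG1], with Deift–Simon operators [DS]. The usual propagation observables fail here, because the particle number is not conserved and there is no Galilean invariance. We build them instead from the densities of energy and momentum, whose relevance to completeness was stressed by Buchholz [B]. The Pauli principle lets us dominate all collision terms by the free part of the commutator, uniformly in the particle number. This plays the role that repulsivity has in Lavine's theorem [La].

We do not remove the ultraviolet cutoff, and $\kappa_0$ depends on it. The method uses Fermi statistics and exact conservation of momentum. It therefore covers neither bosons nor lattice models with umklapp processes.

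Let us compare the result with earlier work. For the weakly coupled $\phi^4_2$ model, completeness is known for energies in $[0,3m-\varepsilon]\cup[3m+\varepsilon,4m-\varepsilon]$; see [SZ, CD] and the discussion in [DyG]. For the translation invariant massive Nelson model it is known below the two-boson threshold [DyM]. For a single electron coupled to photons it is known at low energy with an infrared cutoff [FGS].

Results at all energies concern spatially localized interactions [BM, DG1, DG2] or special two-dimensional models, such as those with factorizing scattering matrices [Le]. Small coupling $N$-body theory [IO] needs a coupling that decreases with $N$. Even with conserved particle number, nonquadratic dispersion relations are poorly understood beyond two particles [BDN, Section 7.2].

Section 2 constructs the quasiparticles and the wave operators. Section 3 studies their scattering and ends with the precise versions of Theorems 1.1 and 1.2.

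## 2. Quasiparticles of the Fermi field

### 2.1. Assumptions

Let $B_r$ be the closed ball of radius $r$, and $\langle y\rangle=(1+|y|^2)^{1/2}$. Scalar products are antilinear in the first argument. Suppressing component indices, we write
$$V=\sum_{n,n'}\int\delta\Big(\sum k_i-\sum k_j'\Big)V_{nn'}(k;k')\,a^*(k_1)\cdots a^*(k_n)\,a(k'_1)\cdots a(k'_{n'})\,dk\,dk'.$$
We call $(n,n')$ the *type* of a term. We assume:

* **(A1)** The sum is finite, $n+n'$ is even and positive, and $V=V^*$. The kernels are smooth and vanish unless all momenta lie in $B_\Lambda$.
* **(A2)** $V$ is invariant under a group $\mathsf G$ of maps $f(k)\mapsto Uf(R^{-1}k)$, with $U\in U(\nu)$ and $R\in O(d)$. Every continuous matrix function of $k$ commuting with $\mathsf G$ is scalar.
* **(A3)** Either $d\ge3$ or $\nu=1$.

**Example 2.1.** For $\nu=1$, (A2) holds with the trivial group. For the Dirac model take a smooth radial cutoff. Gauge invariance and charge conjugation reduce an invariant matrix to two equal spin blocks. By rotation invariance each block has the form $c_1(|k|)+c_2(|k|)\,\sigma\cdot k$, and parity gives $c_2=0$.

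The modes with $|k|>\Lambda$ form a free tensor factor, which we drop. Thus our algebra $\mathfrak A$ is the CAR algebra over $L^2(B_\Lambda;\mathbb C^\nu)$. Its Fock space is denoted $\mathcal F_\Lambda$.

### 2.2. Lattice representation

A change of units replaces $(m,\Lambda)$ by $(am,a\Lambda)$. We take $a$ small and keep the names $m,\Lambda$. Then $B_{3\Lambda}$ lies inside $\mathbb T^d=[-\pi,\pi)^d$, and $(n+n')\Lambda<\pi$ for all terms of $V$.

We embed $\mathcal F_\Lambda$ in the fermionic Fock space $\mathcal F$ over $L^2(\mathbb T^d;\mathbb C^\nu)=\ell^2(\mathbb Z^d;\mathbb C^\nu)$. The added modes do not interact. Let $\mathbf p(k)$ be smooth, periodic and equal to $k$ on $B_{2\Lambda}$. Put $P=d\Gamma(\mathbf p)$ and $N=d\Gamma(1)$, and fix $p=d+4$.

**Lemma 2.2.** *For small $a$ and some $\epsilon>0$, the function $\omega|_{B_{2\Lambda}}$ has a smooth real extension to $\mathbb T^d$, again denoted $\omega$, whose Fourier coefficients satisfy*
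$$\hat\omega(0)-\sum_{y\ne0}|\hat\omega(y)|(1+\epsilon|y|)^p\ge m/2.\tag{2.1}$$

*Proof.* Let $\omega_1(k)=(m^2+2d-2\sum_l\cos k_l)^{1/2}$. The nonconstant Taylor coefficients of $\sqrt{1-z}$ are negative, so $\hat\omega_1(y)\le0$ for $y\neq0$. Hence
$$\hat\omega_1(0)-\sum_{y\neq0}|\hat\omega_1(y)|=\omega_1(0)=m.$$
Take the extension $\omega_1+\vartheta(k/\Lambda)(\omega-\omega_1)$, where $\vartheta\in C_c^\infty(B_3)$ equals $1$ on $B_2$. The second summand is $a^3r_a(k/a)$ with $r_a$ bounded in $C_c^\infty$. Its Fourier coefficients have $\ell^1$ norm $O(a^3)$, while $m$ is of order $a$. This gives the lower bound $3m/4$ for $\epsilon=0$, and dominated convergence gives (2.1). ∎

### 2.3. Interactions and their Liouvilleans

A *mode* is a pair $\xi=(x,\sigma)\in\mathbb Z^d\times\{1,\dots,\nu\}$. For finite sets of modes $I,J$, let $a_I^*a_J$ be the corresponding normally ordered monomial. Its *support* is $I\cup J$.

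An *interaction* is a formal translation invariant sum $X=\sum X_{IJ}a_I^*a_J$ of even monomials, taken modulo constants. For $\mu\ge1$ we set
$$\|X\|_\mu=\sum_{[I,J]}|X_{IJ}|\,\mathrm e^{\mu|I\cup J|}\big(1+\epsilon\operatorname{diam}(I\cup J)\big)^p,$$
where the sum runs over translation classes. Both $V$ and $d\Gamma(\omega)$ have finite norm for every $\mu$. The Liouvillean of $X$ is $L_X=[X,\cdot\,]$. It does not see constants, so the extensive vacuum energy never appears.

**Lemma 2.3.** *For $\delta>0$,*
$$\|L_T^jX\|_\mu\le j!\,\big(2\delta^{-2}\|T\|_{\mu+2\delta}\big)^j\|X\|_{\mu+2\delta}.\tag{2.2}$$

*Proof.* On one mode, a product of two of $a,a^*,a^*a$ is zero, one of these three, or $1-a^*a$. Since $1+\mathrm e^\mu\le \mathrm e^{2\mu}$, the weighted sum of coefficients is submultiplicative for monomials with intersecting supports. An even monomial commutes with every monomial of disjoint support.

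Consider a nested commutator of monomials with support sizes $s_0,\dots,s_j$, and let $s=\sum s_i$. At most $s^js_1\cdots s_j$ relative positions contribute, and each gives $2^j$ products. Now use $s^j\le j!\,\delta^{-j}\mathrm e^{\delta s}$ and $s_i\le\delta^{-1}\mathrm e^{\delta s_i}$. ∎

The same bound holds when $X$ is an observable, with the norm summed over all monomials. For self-adjoint $T$, the series $\mathrm e^{itL_T}$ therefore converges on such observables for small $|t|$. It extends to a group of automorphisms by Robinson's argument [BR, Theorem 6.2.4], which applies unchanged to even fermionic interactions. This defines the dynamics of (1.1).

We call an interaction *admissible* if its momentum kernels

* are $\mathsf G$-invariant;
* vanish unless all momenta lie in $B_\Lambda$ and $\sum k_i=\sum k_j'$ holds in $\mathbb R^d$.

These properties survive contractions of kernels and norm limits. Hence admissibility is preserved by commutators, by $L_{d\Gamma(\omega)}$ and by projection onto a type. Admissible interactions commute with $P$. The groups they generate, alone or added to $d\Gamma(\omega)$, preserve $\mathfrak A$, as the series shows.

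### 2.4. Dressing

Terms with $n,n'\ge2$ are called *collision terms*, and $V^{\rm col}$ is the collision part of $V$. Terms that are neither collision terms nor of type $(1,1)$ are called *nonresonant*. Let $\mathcal B$ be the projection onto them.

**Lemma 2.4.** *Let $2\le\mu\le3$. Let $Y,R$ be admissible and self-adjoint, with $\mathcal BY=0$, $\mathcal BR=R$ and $\|Y\|_\mu$ small. There is an admissible nonresonant $T=-T^*$ such that*
$$\mathcal B[d\Gamma(\omega)+Y,T]=R,\qquad\|T\|_\mu\le C\|R\|_\mu.$$

*Proof.* Let $\|\cdot\|_\mu'$ be the norm with the additional weight $|I\cup J|$. We first show that
$$\|L_{d\Gamma(\omega)}^{-1}R\|'_\mu\le C\|R\|_\mu.\tag{2.3}$$
By taking adjoints, it suffices to treat the types $(n,0)$ and $(n,1)$. For these, $\mathrm e^{\mu|I\cup J|}$ is comparable to $\mathrm e^{\mu n}$.

The Liouvillean multiplies the kernel by $\Delta=\sum\omega(k_i)-\sum\omega(k_j')$, the argument of the Golden Rule delta function. On the support of the kernel, $\Delta\ge nm$ for the type $(n,0)$. For the type $(n,1)$ we have $n\ge3$, and the triangle inequality in $\mathbb R^{1+d}$ gives
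$$\Delta\ge\sqrt{n^2m^2+|k'|^2}-\omega(k')\ge c>0.$$
So for each $n$, division by $\Delta$ is multiplication by a smooth periodic function, which is bounded in our norm.

For large $n$, use the weight $\mathrm e^{\mu n}$ and regard the kernel as an antisymmetric function of positions. By (2.1), the Liouvillean equals $n\hat\omega(0)$ plus an operator of norm at most $n(\hat\omega(0)-m/2)+C$. Its inverse is $O(1/n)$, which proves (2.3).

Next,
$$\|\mathcal B[Y,T]\|_\mu\le8\|Y\|_\mu\|T\|_\mu'.\tag{2.4}$$
Indeed, in each collision monomial of $Y$ mark two creation and two annihilation operators. If no marked mode lies in the support of a monomial of $T$, their products contain only collision terms. So a monomial of $T$ with support size $s$ contributes in at most $4s$ relative positions. For one-body monomials of $Y$ the number is at most $2s$.

By (2.3) and (2.4), the map $T\mapsto L_{d\Gamma(\omega)}^{-1}(R-\mathcal B[Y,T])$ is a contraction. Uniqueness of its fixed point gives $T^*=-T$. ∎

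**Proposition 2.5.** *For small $\kappa$, there is an automorphism $\gamma$ of $\mathfrak A$, commuting with translations, that carries the dynamics of $H^{\rm bare}$ to that of*
$$H=H_0+W,\qquad H_0=d\Gamma(e).$$
*Here $e$ is a real scalar function equal to $\omega$ outside $B_\Lambda$, and $W=W^*$ is an admissible sum of collision terms. Moreover,*
$$\|d\Gamma(e-\omega)\|_2\le C|\kappa|,\qquad\|W-\kappa V^{\rm col}\|_2\le C\kappa^2.\tag{2.5}$$

*Proof.* Start from $R_0=\kappa\mathcal BV$, $Y_0=\kappa V-R_0$, and put $\mu_j=2+2^{-j}$. Given $Y_j,R_j$, take $T_j$ from Lemma 2.4 and write
$$\mathrm e^{L_{T_j}}\big(d\Gamma(\omega)+Y_j+R_j\big)=d\Gamma(\omega)+Y_{j+1}+R_{j+1},$$
where $R_{j+1}$ is the nonresonant part. By construction,
$$R_j+[T_j,d\Gamma(\omega)+Y_j]=(1-\mathcal B)[T_j,Y_j].$$
With $r_j=\|R_j\|_{\mu_j}$, the bound (2.2) gives
$$r_{j+1}\le C16^jr_j^2,\qquad\|Y_{j+1}-Y_j\|_{\mu_{j+1}}\le C16^jr_j\big(r_j+\|Y_j\|_{\mu_j}\big),$$
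as long as $4^jr_j$ and $\|Y_j\|_{\mu_j}$ are small. Induction yields $r_j\le16^{-j}(C|\kappa|)^{2^j}$. Thus $Y_j$ converges in $\|\cdot\|_2$ to $Y_0+O(\kappa^2)$. The one-body part of the limit is scalar by (A2).

By (2.2), the automorphisms $\mathrm e^{L_{T_j}}\cdots \mathrm e^{L_{T_0}}$ and their inverses converge on local observables, hence everywhere. Call the limit $\gamma$. For small times the intertwining relation passes to the limit in the convergent series. The group property extends it to all times. ∎

We now realize $H$ on $\mathcal F$. If $|m_x|\le1$, then
$$\Big|\sum_xm_x(\phi'|a^*_{I+x}a_{J+x}\phi)\Big|^2\le\sum_x\|a_{I+x}\phi'\|^2\sum_x\|a_{J+x}\phi\|^2.\tag{2.6}$$
For nonempty $J$, the last sum is at most $(\phi|N\phi)$. Each translation class shifts $N$ by a fixed amount. Hence $\pm W\le C|\kappa|N$ and $\|W\phi\|\le C|\kappa|\|N\phi\|$. So $H$ is self-adjoint on the domain of $N$, and
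$$\tfrac m4N\le H\le CN.\tag{2.7}$$

The operator $H$ commutes with $P$, preserves $\mathcal F_\Lambda$ and annihilates the Fock vacuum $\Omega$. It implements the dynamics, since $H^jA\Omega=(L_H^jA)\Omega$ for local $A$, and these vectors $A\Omega$ are analytic by (2.2).

It follows that $A\mapsto(\Omega|\gamma(A)\Omega)$ is a pure translation invariant ground state of (1.1), which tends to the Fock state as $\kappa\to0$. Its GNS space is $\mathcal F_\Lambda$, with energy $H$ and momentum $P$. Since $W$ vanishes on one-particle vectors, Theorem 1.1(1) is proved.

### 2.5. Wave operators

Let $\mathcal C$ be the span of the vectors $a^*(f_1)\cdots a^*(f_n)\Omega$, where the $f_i$ are smooth with disjoint supports in $B_\Lambda$. It is dense in $\mathcal F_\Lambda$.

**Lemma 2.6.** *For $\phi\in\mathcal C$ we have $\|W\mathrm e^{-itH_0}\phi\|\le C_\phi|\kappa|\langle t\rangle^{-2}$. Hence the isometries*
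$$S^\pm=\operatorname*{s-lim}_{t\to\pm\infty}\mathrm e^{itH}\mathrm e^{-itH_0}$$
*exist on $\mathcal F_\Lambda$.*

*Proof.* The function $e$ is $C^p$ and strictly convex on $B_{2\Lambda}$, so the sets $\nabla e(\operatorname{supp}f_i)$ are disjoint. By nonstationary phase, $(\mathrm e^{-ite}f_i)(x)=O(t^{-2})$ when $x/t$ lies outside a neighbourhood of the $i$-th set. Therefore
$$\sum_x\|a_{J+x}\mathrm e^{-itH_0}\phi\|^2=O(t^{-4})\qquad\text{if }|J|\ge2,\ \operatorname{diam}J\le c|t|.$$
The monomials of larger diameter have total weight $O(|\kappa||t|^{-p})$. Apply (2.6) and Cook's method. ∎

The ranges of $S^\pm$ are the spaces of Haag–Ruelle scattering states built from the dressed creation operators $\gamma^{-1}(a^*(f))$.

## 3. Scattering of quasiparticles

Throughout this section $t\ge1$. We will also need the doubled system
$$\mathcal F'=\mathcal F\otimes\mathcal F,\qquad H'=H\otimes1+1\otimes H.$$
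We identify $\mathcal F'$ with the Fock space with $2\nu$ components. All estimates of Subsections 3.1–3.3 hold for it too, and primes denote the corresponding objects.

### 3.1. Phase space estimates

Put $v=\nabla e$. On $B_{2\Lambda}$, both $v(k)$ and $k/e(k)$ are $O(\kappa)$-close in $C^{p-1}$ to the diffeomorphism $k/\omega(k)$. They coincide with it for $|k|\ge\Lambda$. Hence both map $B_{2\Lambda}$ diffeomorphically onto the same ball $B_{r_0}$, with $r_0<1$.

Define $w$ by $w(v(k))=k/e(k)$ on $B_{r_0}$ and $w(u)=u$ elsewhere. Then $w-\mathrm{id}=O(\kappa)$ in $C^{p-1}$.

Let $q(u)\in B_{2\Lambda}$ be the preimage under $v$ of the point of $B_{r_0}$ nearest to $u$. Choose a smooth $0\le\zeta\le1$, equal to $1$ on $B_\Lambda$ and supported in $B_{3\Lambda/2}$. Set
$$\varrho(u,k)^2=|\mathbf p(k)-q(u)|^2+1-\zeta(k).$$
This function measures how far a particle at $x=tu$ is from moving with velocity $u$. Considering $|k|\le3\Lambda/2$ and $|k|>3\Lambda/2$ separately, we find
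$$\begin{aligned}&\operatorname{dist}_{\mathbb T^d}(k,q(u))+\min(1,|v-u|)\le C\varrho,\\ &\varrho^2\le C\min(1,|v-u|^2)+C(1-\zeta).\end{aligned}\tag{3.1}$$

A *symbol* is a function $c(u,k)=\sum_yc_y(u)\mathrm e^{iky}$ with
$$\sum_y\langle y\rangle\big(\|c_y\|_\infty+\|\nabla c_y\|_\infty\big)<\infty.$$
Choose a smooth compactly supported partition $\chi_z(x)=\chi(x/\sqrt t-z)$, $z\in\mathbb Z^d$, with $\sum_z\chi_z^2=1$. Put
$$\operatorname{Op}_t(c)=\sum_z\chi_z\,c(z/\sqrt t,k)\,\chi_z.$$
This quantization preserves positivity. Comparing coefficients gives
$$\operatorname{Op}_t(c)=\sum_yc_y(x/t)\mathrm e^{iky}+O(t^{-1/2}).$$
We say that a one-particle operator $c_t$ *has symbol* $c$ if $c_t=\operatorname{Op}_t(c)+O(t^{-1/2})$ in norm. By the last formula, symbols respect products and adjoints.

Define
$$b_t=\operatorname{Op}_t(\varrho^2)+t^{-1/2},\qquad\mathcal D_t=d\Gamma(b_t),\qquad[\phi]_t=\|\mathcal D_t^{1/2}(N+1)^{-1/2}\phi\|.$$
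Then $[\phi]_t\le C\|\phi\|$. If $c_t$ has symbol $c$, positivity gives
$$|c|\le C\varrho^2,\ c_t=c_t^*\ \Longrightarrow\ \pm c_t\le Cb_t;\qquad\quad |c|\le C\varrho\ \Longrightarrow\ c_t^*c_t\le Cb_t.\tag{3.2}$$

Let $M=\sum M_{IJ}a_I^*a_J$ be a sum of collision monomials, not necessarily translation invariant. In the doubled system we require each monomial to belong to one copy. Set
$$|||M|||=\sum_{[I,J]}\sup_x|M_{I+x,J+x}|\;|I\cup J|\,\langle\operatorname{diam}(I\cup J)\rangle^2.$$
The next lemma is where the Pauli principle enters. Its frequency decomposition resembles Rumin's proof of the Lieb–Thirring inequality [R].

**Lemma 3.1.** *We have*
$$|(\phi'|M\phi)|\le C|||M|||\,\|\mathcal D_t^{1/2}\phi'\|\,\|\mathcal D_t^{1/2}\phi\|,\qquad\|(N+1)^{-1}M\phi\|\le C|||M|||\,[\phi]_t.$$

*Proof.* Let $\xi,\xi'$ be distinct modes of one copy, located at the sites $0$ and $y$. We claim that
$$\sum_x\|a_{\xi+x}a_{\xi'+x}\phi\|^2\le C\langle y\rangle^2(\phi|\mathcal D_t\phi).\tag{3.3}$$
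Together with (2.6), this gives the first inequality. For the second, use $\mathcal D_t\le CN$ on $\phi'$ and move one factor $(N+1)^{-1/2}$ through each translation class. This costs at most $(1+|J|)^{1/2}$.

To prove (3.3), fix $z$, and put $q=q(z/\sqrt t)$ and $A(f)=a(\chi_zf)$. These operators anticommute, and $\|A(f)\|\le\|f\|$. We first show that
$$\sum_x\|A(\delta_{\xi+x})A(\delta_{\xi'+x})\phi\|^2\le C\langle y\rangle^2K_z,\qquad K_z=\big(\phi\big|d\Gamma(\chi_z\operatorname{dist}(k,q)^2\chi_z)\phi\big).\tag{3.4}$$

If $\nu=1$, we may replace $\delta_{x+y}$ by $(\mathrm e^{-iky}-\mathrm e^{-iqy})\delta_x$, because $A(\delta_x)^2=0$. This gives (3.4).

Let $d\ge3$. Take $\Theta\in C_c^\infty(B_1)$ equal to $1$ near $0$. Put $\Theta_0=1$ and $\Theta_j(k)=\Theta(2^j(k-q))$ for $j\ge1$. Write $A^j_\xi=A(\Theta_j\delta_\xi)$. Then $\|A^j_\xi\|\le C2^{-jd/2}$, and telescoping gives
$$A^0_\xi A^0_{\xi'}=\sum_{j\ge0}\Big(A_\xi^j(A^j_{\xi'}-A^{j+1}_{\xi'})-A^{j+1}_{\xi'}(A^j_\xi-A^{j+1}_\xi)\Big).$$
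Since $|\Theta_j-\Theta_{j+1}|\le C2^j\operatorname{dist}(k,q)$,
$$\sum_x\|(A^j_{\xi+x}-A^{j+1}_{\xi+x})\phi\|^2\le C4^jK_z.$$
Now (3.4) follows from $\sum_j2^{j(1-d/2)}<\infty$.

By (3.1), $\sum_zK_z\le C(\phi|\mathcal D_t\phi)$. For $|y|\le c\sqrt t$ we have $\sum_z\chi_z(x)^2\chi_z(x+y)^2\ge c$, so summing (3.4) over $z$ proves (3.3). For larger $|y|$ use $N\le\sqrt t\,\mathcal D_t$. ∎

### 3.2. Propagation estimate

For an interaction $X$ and a function $\alpha$ on $\mathbb R^d$, let $X[\alpha]$ be obtained by multiplying each monomial by $\alpha(x/t)$. Here $x$ is the lexicographically first site of its support. We write $\mathbf D=\partial_t+i[H,\cdot\,]$.

**Lemma 3.2.** *Let $\alpha,\beta_1,\dots,\beta_d$ be bounded real $C^2$ functions whose first and second derivatives are bounded by $C_0\langle u\rangle^{-1}$. Put*
$$Q_t=H[\alpha]+\sum_lP_l[\beta_l].$$
*Then $t\,\mathbf DQ_t=d\Gamma(c_t)+M_t$, where $|||M_t|||\le C|\kappa|$ and $c_t$ has symbol*
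$$c=(v(k)-u)\cdot\nabla_u\big(\alpha(u)e(k)+\beta(u)\cdot\mathbf p(k)\big).$$
*The constants depend on $\alpha,\beta$ only through $C_0$.*

*Proof.* We have $t\,\partial_tX[\alpha]=-X[u\cdot\nabla\alpha]$. Taylor expansion of the commutator of the one-body parts gives the rest of $c$, with an error $O(1/t)$ in $c_t$.

The remaining commutators contain at least one monomial of $W$, and they produce only collision monomials. The identities $[H,H]=[H,P_l]=0$ hold coefficientwise. So in the coefficient of each resulting monomial we may subtract from $\alpha,\beta$ their values at the first site of that monomial. The differences are bounded by $C/t$ times the diameter of the union of the two supports. The counting of Lemma 2.3 and (2.5) now give $|||M_t|||\le C|\kappa|$. ∎

We apply this with
$$\alpha=F(w)-w\cdot\nabla F(w),\qquad\beta=\nabla F(w),\qquad w=w(u),\tag{3.5}$$
for a real function $F$. For $|k|\le2\Lambda$ we then have
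$$c=e(k)\,\big(w'(u)(v-u)\big)\cdot\nabla^2F(w(u))\,\big(w(v)-w(u)\big),\tag{3.6}$$
which vanishes to second order at $v=u$.

Put $\mathcal M_t=d\Gamma(1+\log\langle x/t\rangle)$.

**Proposition 3.3.** *Let $\kappa$ be small, $1\le s\le t$, $\phi_s\in\mathcal F_\Lambda$ and $\phi_r=\mathrm e^{-i(r-s)H}\phi_s$. Then*
$$(\phi_t|\mathcal M_t\phi_t)+\int_s^t(\phi_r|\mathcal D_r\phi_r)\frac{dr}r\le C(\phi_s|\mathcal M_s\phi_s).$$

*Proof.* Take $F(w)=2\langle w\rangle-\log\langle w\rangle-4$. Then $\beta$ is bounded, and $-\alpha$ is positive and comparable to $1+\log\langle u\rangle$. The derivatives of $\alpha,\beta$ satisfy the hypotheses of Lemma 3.2. We have
$$\nabla^2F=(2-\langle w\rangle^{-1})\nabla^2\langle w\rangle+\langle w\rangle^{-4}ww^T.$$
Let $|k|\le2\Lambda$, $\eta=v-u$ and $A=\nabla^2F(w(u))$. Then
$$\eta\cdot A\eta\ge c_0\min(1,|\eta|^2),\qquad|A\eta|\le C\min(1,|\eta|),\qquad\|A\|\le C.$$
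Both $w'(u)\eta$ and $w(v)-w(u)$ equal $\eta+O(\kappa\min(1,|\eta|))$. By (3.6) and (3.1),
$$c\ge c_1\varrho^2-C(1-\zeta)$$
on the whole torus, with $c_1>0$ independent of small $\kappa$.

The operator $d\Gamma(1-\zeta)$ vanishes on $\mathcal F_\Lambda$. Lemmas 3.1 and 3.2 therefore give, as forms on $\mathcal F_\Lambda$,
$$t\,\mathbf DQ_t\ge(c_1-C|\kappa|)\mathcal D_t-Ct^{-1/2}N.\tag{3.7}$$
We fix $\kappa_0$ so that $C\kappa_0\le c_1/2$, for the doubled system as well.

The one-body part of $H[|\alpha|]$ differs from $d\Gamma(|\alpha|^{1/2}e|\alpha|^{1/2})$ by $O(N)$. Its collision part is bounded by $C|\kappa|\,d\Gamma(|\alpha|)$, by the Schwarz inequality as in (2.6). Here $\alpha$ is evaluated at $x/t$. Thus
$$c_2\,d\Gamma(|\alpha|)-CN\le-Q_t\le C\mathcal M_t.\tag{3.8}$$
By (2.7), $(\phi_r|N\phi_r)\le C(\phi_s|N\phi_s)$. Integrating (3.7) and using (3.8) proves the claim.

Since $\alpha$ is unbounded, the integration should first be done with $\alpha_R=R\tanh(\alpha/R)$. The bounds of Lemma 3.2 and (3.8) are uniform in $R\ge1$. As $R\to\infty$, the forms $\mathbf DQ_r$ converge term by term and are dominated by $CN/r$, while $d\Gamma(|\alpha_R|)$ increases to $d\Gamma(|\alpha|)$. This justifies the argument. ∎

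No further smallness of $\kappa$ will be needed. From now on constants may depend on energy cutoffs.

Let $\psi_t=\mathrm e^{-itH}\psi$. Call $\psi\in\mathcal F_\Lambda$ *localized* if $(\psi_1|\mathcal M_1\psi_1)<\infty$. Such vectors are dense, and they satisfy $\int_1^\infty[\psi_t]_t^2\,dt/t<\infty$. Summing these integrals with small weights over a countable dense set, we find times $t_n\to\infty$ such that
$$[\psi_{t_n}]_{t_n}\to0\qquad\text{for all }\psi\in\mathcal F_\Lambda.\tag{3.9}$$
The extension to all $\psi$ uses $[\phi]_t\le C\|\phi\|$. We fix this sequence.

### 3.3. Asymptotically conserved operators

A uniformly bounded family $X_t$ is called *tame* if $[X_t\phi]_t\le C[\phi]_t$, and *small* if $\|X_t\phi\|\le C[\phi]_t$. Small families are tame. A product of the form bounded $\times$ small $\times$ tame is small.

For a matrix function $z(k)$ of norm at most $1$, put $\|z\|_*=1+\sum_y\langle y\rangle|\hat z(y)|$. A *momentum operator* is an integral $\int\Gamma(z_r)\,d\lambda(r)$ with $\int\|z_r\|_*\,d|\lambda|(r)<\infty$. These operators preserve the momentum cutoff and are closed under products and adjoints.

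For $b\ge0$ we have $\Gamma(z)^*d\Gamma(b)\Gamma(z)\le d\Gamma(z^*bz)$. Commuting $z$ with $\chi_z$ gives $z^*b_tz\le C\|z\|_*^2b_t$, and the same bound holds for the weight $1+\log\langle x/t\rangle$. Hence momentum operators are tame, and uniformly bounded in the norms $\|\mathcal M_t^{1/2}\cdot\|$.

For real $g\in C^{d+2}$, the norm $\|\mathrm e^{irg}\|_*$ grows polynomially in $r$. By Fourier transformation, Schwartz functions of $(H_0,d\Gamma(g))$ are momentum operators. So is $(H_0-\lambda)^{-1}$ for nonreal $\lambda$, with a constant polynomial in $|\operatorname{Im}\lambda|^{-1}$.

We call a momentum operator $G$ *asymptotically conserved* if there is a uniformly bounded $C^1$ family $X_t$ such that $X_t-G$ and $X_t^*-G^*$ are small, and
$$|(\phi'|\mathbf DX_t\,\phi)|\le Ct^{-1}[\phi']_t[\phi]_t.\tag{3.10}$$
We allow $G:\mathcal F\to\mathcal F'$, in which case $\mathbf DX=\partial_tX+i(H'X-XH)$. The families $X_t,X_t^*$ are tame. By the Leibniz rule, sums, adjoints and products of asymptotically conserved operators are asymptotically conserved.

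**Lemma 3.4.** *If $G$ is asymptotically conserved and $\psi\in\mathcal F_\Lambda$, then $\xi_n=\mathrm e^{it_nH'}G\psi_{t_n}$ converges. (For $G:\mathcal F\to\mathcal F$, read $H$ for $H'$.)*

*Proof.* We may assume that $\psi$ is localized. Let $s=t_j\le t=t_n$ and $\Phi_r=\mathrm e^{-i(r-s)H'}G\psi_s$. By Proposition 3.3, $(\Phi_s|\mathcal M_s\Phi_s)\le C$. Applying the proposition to $\Phi$ gives $\int_s^\infty[\Phi_r]_r^2\,dr/r\le C$, uniformly in $s$.

Differentiate $(\Phi_r|X_r\psi_r)$ and use (3.10) to obtain
$$\big|(\xi_j|\xi_n)-\|\xi_j\|^2\big|\le C[\psi_s]_s+C[\psi_t]_t+C\Big(\int_s^\infty[\psi_r]_r^2\frac{dr}r\Big)^{1/2}.$$
By (3.9), the right side is at most $\varepsilon_j\to0$, uniformly in $n\ge j$. Thus
$$0\le\|\xi_n-\xi_j\|^2\le\|\xi_n\|^2-\|\xi_j\|^2+2\varepsilon_j.$$
It follows that the bounded sequence $\|\xi_n\|$ converges, and then that $\xi_n$ is Cauchy. ∎

**Lemma 3.5.** *Let $f,h\in C_c^\infty(\mathbb R)$ and $g\in C^\infty(\mathbb T^d)$ be real.*

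1. *$(N+1)^{1/2}(f(H)-f(H_0))$ is small. In particular, $f(H_0)$ is asymptotically conserved.*
2. *$G_g=f(H_0)^2d\Gamma(g)$ and $h(G_g)$ are asymptotically conserved.*

*Proof.* (1) By the Helffer–Sjöstrand formula, $f(H)-f(H_0)$ is an integral of
$$(H-\lambda)^{-1}W(H_0-\lambda)^{-1}$$
over a compact set, against a density that vanishes to infinite order on the real axis. The operator $(H-\lambda)^{-1}(N+1)$ is $O(|\operatorname{Im}\lambda|^{-1})$, and $(N+1)^{-1}W$ is small by Lemma 3.1. Hence $f(H)-f(H_0)$ is small.

Take $f_1\in C_c^\infty$ equal to $1$ on $\operatorname{supp}f$, and write
$$f(H)-f(H_0)=f(H)\big(f_1(H)-f_1(H_0)\big)+\big(f(H)-f(H_0)\big)f_1(H_0).$$
In the first term, $f(H)$ absorbs the factor $(N+1)^{1/2}$. In the second, the particle number on the right is bounded, so $W$ is small there without a weight. The resolvent of $H$ then absorbs $(N+1)^{1/2}$. This proves (1), with $X_t=f(H)$. Since $\mathcal D_t\le CN$, it also gives
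$$\|\mathcal D_t^{1/2}f(H)\phi\|\le C[\phi]_t.\tag{3.11}$$

(2) Choose $F\in C_c^p(\mathbb R^d)$ with $e(k)F(k/e(k))=g(k)$ on $B_{2\Lambda}$. Define $Q_t$ by (3.5), and put $X_t=f(H)Q_tf(H)$. By (3.6) and (3.1), $|c|\le C\varrho^2$. So (3.10) follows from (3.2), Lemmas 3.1 and 3.2, and (3.11).

The one-body part of $Q_t-d\Gamma(g)$ has the symbol $\alpha e+\beta\cdot\mathbf p-g$. It is bounded and vanishes where $u=v(k)$, $|k|\le2\Lambda$, so it is $O(\varrho)$. Use (3.2), the inequality $d\Gamma(c)^*d\Gamma(c)\le Nd\Gamma(c^*c)$ and Lemma 3.1. They show that $(N+1)^{-1}(Q_t-d\Gamma(g))$ is small. Hence so is
$$\begin{aligned}X_t-G_g={}&f(H)Q_t\big(f(H)-f(H_0)\big)+f(H)\big(Q_t-d\Gamma(g)\big)f(H_0)\\&+\big(f(H)-f(H_0)\big)d\Gamma(g)f(H_0).\end{aligned}$$

The operator $\mathrm e^{irG_g}-1$ is a smooth compactly supported function of $(H_0,d\Gamma(g))$, with derivatives polynomial in $r$. Thus $\mathrm e^{irG_g}$ is tame with a constant polynomial in $r$. The formula
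$$\mathrm e^{irX_t}-\mathrm e^{irG_g}=i\int_0^r\mathrm e^{i(r-s)X_t}(X_t-G_g)\mathrm e^{isG_g}\,ds$$
shows that this difference is small, and hence that $\mathrm e^{irX_t}$ is tame. Both constants are polynomial in $r$. Finally,
$$\mathbf D\mathrm e^{irX_t}=i\int_0^r\mathrm e^{isX_t}(\mathbf DX_t)\mathrm e^{i(r-s)X_t}\,ds$$
satisfies (3.10) with a polynomial constant. Integrating against $\hat h(r)$ proves the claim for $h(G_g)$, with the family $h(X_t)$. ∎

Let $\mathcal X=\bigsqcup_{n\ge0}B_\Lambda^n/S_n$ be the space of finite configurations of momenta. Functions on $\mathcal X$ act on $\mathcal F_\Lambda$ by multiplication.

**Proposition 3.6.** *There is a projection valued measure $\mathsf E$ on $\mathcal X$, acting on $\mathcal F_\Lambda$, such that*
$$\operatorname*{s-lim}_n\mathrm e^{it_nH}G\mathrm e^{-it_nH}=\int G\,d\mathsf E,\qquad G\in C_0(\mathcal X).$$
*Moreover, $H=\int\sum_ie(k_i)\,d\mathsf E$ and $P=\int\sum_ik_i\,d\mathsf E$.*

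*Proof.* By Lemmas 3.4 and 3.5, the limit exists on the algebra generated by the functions $f(H_0)$ and $G_g$. This algebra is dense in $C_0(\mathcal X)$ by the Stone–Weierstrass theorem. The limit is a $*$-homomorphism.

By Lemma 3.5(1) and (3.9), it sends $f(H_0)$ to $f(H)$. So it is nondegenerate, and the formula for $H$ holds. The formula for $P$ holds because $P$ commutes with $H$. ∎

### 3.4. Splitting into two clusters

Fix a coordinate $l$ and numbers $u_0\in\mathbb R$, $\delta>0$, $E>0$. We separate the particles lying on the two sides of the hyperplane $v_l=u_0$.

Choose a smooth $g\ge0$ with $g=1$ where $|v_l-u_0|\le4\delta$ and $g=0$ where $|v_l-u_0|\ge5\delta$. Choose real $f\in C_c^\infty(\mathbb R)$ equal to $1$ on $[0,E]$, and real $h\in C_c^\infty(]{-1},1[)$ with $h(0)=1$. Put
$$G=f(H_0)^2h(d\Gamma(g)).$$
On the range of $G$ the particle number is bounded, and all momenta lie in $K=\{|v_l-u_0|>4\delta\}$.

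By Lemma 3.5, $G$ is asymptotically conserved, with a family $Z_t=f(H)h(X_t)f(H)$. Here $X_t$ is built with a cutoff equal to $1$ on $\operatorname{supp}f$. Because of the outer factors $f(H)$, the family $(N+1)^{1/2}(Z_t-G)$ is small as well.

Choose smooth $j_1,j_2\ge0$ with $j_1^2+j_2^2=1$, such that $j_1=1$ where $v_l\le u_0-4\delta$ and $j_2=1$ where $v_l\ge u_0+4\delta$. With $j\varphi=(j_1\varphi,j_2\varphi)$, the operator $\Gamma(j):\mathcal F\to\mathcal F'$ is an isometry intertwining $H_0$ and $H_0'$.

**Lemma 3.7.** *$\Gamma(j)G^2$ is asymptotically conserved.*

*Proof.* A smooth partition of space does not commute with interactions that change the particle number. We use an average of sharp partitions instead. Let
$$j^r\varphi=(1_{x_l<r}\varphi,\,1_{x_l\ge r}\varphi),\qquad J_t=\int\theta(u)\Gamma(j^{ut})\,du,$$
where $\theta\ge0$ is smooth, has integral $1$ and is supported in $|u-u_0|\le\delta$. We show that $Z_t'J_tZ_t$ is a suitable family for $G'\Gamma(j)G=\Gamma(j)G^2$.

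We will use the following consequence of (3.1) and (3.2). Suppose $\sigma(u)z(k)$ is a symbol vanishing for $|v(k)-u|<\delta/2$. Then
$$\|\sigma(x/t)z(k)\varphi\|^2\le C(\varphi|b_t\varphi).\tag{3.12}$$

*Comparison with $\Gamma(j)$.* Let $\varphi$ have momenta in $K$, and let $|r/t-u_0|\le\delta$. Then
$$(1_{x_l<r}-j_1)\varphi=-(1_{x_l\ge r}-j_2)\varphi=1_{x_l<r}\,j_2\varphi-1_{x_l\ge r}\,j_1\varphi.$$
In each term on the right, $x_l/t$ and $v_l$ differ by at least $3\delta$. Majorizing the cutoffs by smooth ones, we bound both terms by (3.12).

Telescoping over the bounded number of particles shows that $(J_t-\Gamma(j))G$ and $(J_t^*-\Gamma(j)^*)G'$ are small. So are, therefore,
$$J_tZ_t-\Gamma(j)G\qquad\text{and}\qquad J_t^*Z_t'-\Gamma(j)^*G'.\tag{3.13}$$
This gives the two required smallness properties of $Z_t'J_tZ_t$.

*The derivative of $J_t$.* Let $\sigma$ be a smooth function of $u_l$, equal to $1$ for $|u_l-u_0|\le2\delta$ and supported in $|u_l-u_0|\le3\delta$. Put $\mathcal N_t=d\Gamma(\sigma(x/t)^2+t^{-1})$. We claim that
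$$|(\Phi|\mathbf DJ_t\,\phi)|\le Ct^{-1}\|\mathcal N_t^{1/2}\Phi\|\,\|\mathcal N_t^{1/2}\phi\|.\tag{3.14}$$

Since $j^r$ changes only when $r$ crosses an integer,
$$\partial_tJ_t=\sum_{R\in\mathbb Z}\frac R{t^2}\,\theta(R/t)\big(\Gamma(j^{R+1})-\Gamma(j^R)\big).$$
The $R$-th difference intertwines the numbers $N_R$ of particles in the plane $x_l=R$, and it vanishes when $N_R=0$. Its matrix element is thus at most $2\|N_R^{1/2}\Phi\|\|N_R^{1/2}\phi\|$. Summing over $R$ bounds $\partial_tJ_t$ as in (3.14).

Next consider $H'\Gamma(j^r)-\Gamma(j^r)H$. Every monomial $a_I^*a_J$ of $H$ has $I,J\ne\emptyset$. Its contribution therefore vanishes when its support lies on one side of the cut. Otherwise, fix $\xi\in I$ and $\xi'\in J$. The contribution is bounded by
$$C\big(\|a_\xi^{(1)}\Phi\|+\|a_\xi^{(2)}\Phi\|\big)\|a_{\xi'}\phi\|,$$
where the superscripts label the two copies.

The $\theta$-measure of the cuts that divide a support of diameter $D$ is at most $CD/t$. If $D\le\delta t$, a divided support lies in the region $\sigma=1$. If $D>\delta t$, we use $D/t\le CD^2/t^2$. Summation over monomials with the Schwarz inequality proves (3.14).

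*Conclusion.* By (3.12) and the description of the range of $G$, the family $\mathcal N_t^{1/2}G$ is small. Hence $\mathcal N_t^{1/2}Z_t$ is small, and likewise for $Z_t'$. In
$$\mathbf D(Z_t'J_tZ_t)=(\mathbf DZ_t')J_tZ_t+Z_t'(\mathbf DJ_t)Z_t+Z_t'J_t\,\mathbf DZ_t,$$
the middle term satisfies (3.10) by (3.14). The other two do so because $J_tZ_t$ and $J_t^*Z_t'$ are tame, by (3.13). ∎

### 3.5. Asymptotic completeness

We can now prove the precise form of Theorem 1.1(2).

**Theorem 3.8.** *Assume (A1)–(A3). There is $\kappa_0>0$ such that for $|\kappa|\le\kappa_0$ the operators $S^\pm$ are unitary on $\mathcal F_\Lambda$. They satisfy $HS^\pm=S^\pm d\Gamma(e)$ and $PS^\pm=S^\pm P$.*

*Proof.* The intertwining relations are immediate. We show that $S^+$ is onto. For $S^-$, apply the same argument to the complex conjugate of $H$ in the position basis. Section 3 used only the form (2.5) and the support properties of the kernels, and these are unaffected.

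By (2.7), vectors of energy below $m/4$ are multiples of $\Omega$. Assume inductively that all vectors of energy at most $E-m/4$ lie in $\operatorname{Ran}S^+$. We prove the same for energy at most $E$.

The configurations with $\sum e(k_i)\le E$ are covered by countably many sets of two kinds:

* the diagonals $\Delta_n=\{k_1=\dots=k_n\}$;
* the sets $O$ on which $\sum e(k_i)\le E$, all $|v_l(k_i)-u_0|\ge5\delta$, and $v_l(k_i)-u_0$ takes both signs, with rational $u_0,\delta$.

Indeed, $v$ is injective on $B_\Lambda$. Since $\operatorname{Ran}S^+$ is closed, it suffices to treat vectors in the range of $\mathsf E(\Delta_n)$ or of $\mathsf E(O)$.

*A single cluster.* Let $\psi=\mathsf E(\Delta_n)\psi$ with $n\ge1$. By Proposition 3.6,
$$\psi_t=\mathrm e^{-itn\,e(P/n)}\psi.$$
Every $G\in C_0(\mathcal X)$ commutes with $P$, so $(\psi_t|G\psi_t)$ does not depend on $t$. Consequently
$$(\psi|G\psi)=\int G\,d(\psi|\mathsf E\psi).$$
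Thus the momentum distribution of $\psi$ in Fock space is concentrated on $\Delta_n$. This distribution is absolutely continuous, so $\psi=0$ if $n\ge2$. If $n=1$, then $\psi$ is a one-particle vector and $S^+\psi=\psi$. The case $n=0$ is the vacuum.

*Several clusters.* Let $\psi=\mathsf E(O)\psi$, and take $G,j$ from Subsection 3.4. Since $G=1$ on $O$, we have $(G^2-1)\psi_{t_n}\to0$. By Lemmas 3.4 and 3.7, the limit
$$\Psi=\lim_n\mathrm e^{it_nH'}\Gamma(j)\psi_{t_n}\in\mathcal F_\Lambda\otimes\mathcal F_\Lambda$$
exists. By (3.9), tameness of $\Gamma(j)$ and Lemma 3.5(1) for both systems,
$$\big(f(H')\Gamma(j)-\Gamma(j)f(H)\big)\psi_{t_n}\to0\qquad\text{for all }f\in C_c^\infty.$$
Hence $\Psi$ has total energy at most $E$.

The projection onto the vacuum of the first factor commutes with $H'$. The component of $\Psi$ in its range therefore has norm $\lim_n\|\Gamma(j_2)G^2\psi_{t_n}\|$. This limit is zero by Proposition 3.6, because the function $\Gamma(j_2)G^2$ vanishes on $O$. The same holds for the second factor.

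By (2.7), each factor carries energy at least $m/4$, and hence at most $E-m/4$. The induction hypothesis gives $\Psi=(S^+\otimes S^+)\Phi$ for some $\Phi$. This means that
$$\Gamma(j)\psi_{t_n}-\mathrm e^{-it_nH_0'}\Phi\to0.$$
Applying $\Gamma(j)^*$ gives $\psi_{t_n}-\mathrm e^{-it_nH_0}\Gamma(j)^*\Phi\to0$. Therefore $\psi=S^+\Gamma(j)^*\Phi$. ∎

### 3.6. The scattering operator

Put $S=S^{+*}S^-$. The following is the precise form of Theorem 1.2.

**Theorem 3.9.** *Under the assumptions of Theorem 3.8, $S$ is unitary. For $\phi\in\mathcal C$ and $\phi'\in\mathcal F_\Lambda$,*
$$\lim_{\kappa\to0}\frac1\kappa\big(\phi'|(S-1)\phi\big)=-i\int_{\mathbb R}\big(\mathrm e^{-itd\Gamma(\omega)}\phi'\big|V^{\rm col}\mathrm e^{-itd\Gamma(\omega)}\phi\big)\,dt.\tag{3.15}$$

*Proof.* Unitarity follows from Theorem 3.8. Cook's formula and the intertwining relation give
$$\big(\phi'|(S-1)\phi\big)=-i\int_{\mathbb R}\big(S^+\mathrm e^{-itH_0}\phi'\big|W\mathrm e^{-itH_0}\phi\big)\,dt.$$
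By Lemma 2.6, $S^+\to1$ strongly as $\kappa\to0$, and the integrand is $O(|\kappa|\langle t\rangle^{-2})$. Now use (2.5) and dominated convergence. ∎

**Remark 3.10.** The time integral in (3.15) restricts the kernel of $V^{\rm col}$ to the energy shell. Thus $S\neq1$ for small $\kappa\ne0$ if the antisymmetrized kernel $V_{22}$ is nonzero at a point of that shell with distinct momenta. If $\Lambda>\sqrt3\,m$ and the same holds for $V_{42}$, then two incoming particles produce four outgoing ones with positive probability.
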